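# Finite groups with few projective characters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let θ be an invariant irreducible character of a normal subgroup Z of a finite group Γ, and suppose that exactly k irreducible characters of Γ lie over θ. We prove that Γ/Z is solvable if k ≤ 3. This settles the open case k = 3 and is best possible. For arbitrary k, we prove that the solvable radical of Γ/Z has index bounded in terms of k, and we extend Landau's theorem to projective characters. We also disprove the conjecture that Γ/Z is solvable whenever all characters over θ have the same degree.

## 1. Introduction

All groups are finite, apart from groups of units of algebras. Let $Z\trianglelefteq\Gamma$, let $\theta\in\mathrm{Irr}(Z)$ be $\Gamma$-invariant, and put
$$G=\Gamma/Z,\qquad k=|\mathrm{Irr}(\Gamma\mid\theta)|.$$
If $\theta$ is trivial, Landau's theorem bounds $|G|$ in terms of $k$. In general there is no such bound, even for $k=1$.

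### Previous results

Howlett and Isaacs [HI] proved that $G$ is solvable if $k=1$, confirming a conjecture of Iwahori and Matsumoto. Higgs [Hi] proved that if $k=2$, then the two characters have equal degree and $G$ is solvable.

Whether $k=3$ forces solvability is recorded as open by Martínez, Rizo and Sanus [MRS, §3]. Fan [F, Lemma 2.5] recently showed that $k\ge4$ if $G$ has a quasisimple subnormal subgroup. His solution of Brauer's Problem 21 also bounds $|G|_p$ in terms of $k$, for primes $p$ not dividing the order of the cohomology class attached to $\theta$.

Navarro and Rizo [NR] proved that $G$ is solvable if the characters over $\theta$ are conjugate under automorphisms of $\Gamma$ stabilizing $Z$. They describe as seemingly intractable the conjecture, usually attributed to Humphreys, that equality of the degrees suffices.

### New results

Write $\mathrm{Sol}(G)$ for the solvable radical of $G$.

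**Theorem A.** *If $k\le3$, then $G$ is solvable.*

This is sharp, since $\mathrm{SL}_2(5)$ has four faithful irreducible characters.

**Theorem B.** *There is a function $g$ such that $|G:\mathrm{Sol}(G)|\le g(k)$.*

As far as I know, an extension of the Howlett–Isaacs theorem of this kind was first proposed by Jaikin-Zapirain [JZ]. We deduce it from the next result, which is Landau's theorem when $\theta$ is trivial.

**Theorem C.** *There is a function $f$ such that $|G|/d^2\le f(k)$, where*
$$d=\gcd\{\chi(1)/\theta(1):\chi\in\mathrm{Irr}(\Gamma\mid\theta)\}.$$
*In particular, for each $k$ there are only finitely many possibilities for the ratios $\chi_1(1):\dots:\chi_k(1)$ of the degrees over $\theta$.*

By contrast, equality of the degrees places no restriction on the composition factors.

**Theorem D.** *For every finite group $H$ there is a triple $(\Gamma,Z,\theta)$, with $Z$ central, such that $H$ is a quotient of $\Gamma/Z$ and all characters in $\mathrm{Irr}(\Gamma\mid\theta)$ have the same degree. Hence the equal-degree conjecture is false.*

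### Method

Our strategy resembles that of Guralnick and Navarro [GN]. They replace a hypothesis on all characters by a weaker one that survives induction. They remove normal subgroups of coprime order by taking the $\pi$-part of a linear character. They then prevent characters from being induced by using the scarcity of subgroups of prime power index in simple groups.

Here the weaker hypothesis concerns only certain prime parts of $|G|/d^2$. Normal subgroups of coprime order are removed by taking the $\pi$-part of a cohomology class (Lemma 2.2). The classification of subgroups of prime power index shows that a Clifford reduction which loses no characters can lose no nonabelian composition factor other than $\mathrm{PSL}_2(7)$ (Lemmas 4.1 and 5.2).

Theorems A–C use the classification of finite simple groups. We do not optimize $f$ or $g$.

## 2. The invariant δ

A *pair* $(G,\alpha)$ is a group with a class $\alpha\in H^2(G,\mathbb C^\times)$. Let $\mathbb C^\alpha G$ be the twisted group algebra, with basis $(u_x)_{x\in G}$. For $U\le G$, let $\mathrm{Irr}(U,\alpha)$ be the set of irreducible characters of $\mathbb C^\alpha U$. Their degrees divide $|U|$, and the squares of the degrees sum to $|U|$.

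Let $k(U,\alpha)$ be the number of these characters and $d(U,\alpha)$ the gcd of their degrees. Put
$$\delta(U,\alpha)=|U|/d(U,\alpha)^2 .$$
This is an integer, and $\delta(U,\alpha)\ge k(U,\alpha)$. We omit $\alpha$ when it is clear. The invariant $\delta$ also occurs in [F, Lemma 2.5] and the work cited there.

A triple $(\Gamma,Z,\theta)$ gives a pair $(G,\alpha)$ whose degrees are the numbers $\chi(1)/\theta(1)$ [I, Chapter 11]. So it suffices to prove Theorems A–C for pairs.

**Clifford theory.** Let $N\trianglelefteq G$. Let $\Omega_1,\dots,\Omega_s$ be the $G$-orbits on $\mathrm{Irr}(N,\alpha)$, and let $T_i$ be the stabilizer of $\theta_i\in\Omega_i$. There is a class $\beta_i$ on $T_i/N$ such that $\mathrm{Irr}(T_i/N,\beta_i)$ is in bijection with the set of $\alpha$-characters of $G$ over $\theta_i$. The bijection multiplies degrees by $|\Omega_i|\theta_i(1)$. Put
$$k_i=k(T_i/N,\beta_i),\qquad \delta_i=\delta(T_i/N,\beta_i),\qquad w_i=|\Omega_i|\theta_i(1)^2/|N|.$$
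Then $\sum w_i=1$. If $e_i$ is the gcd of the degrees over $\theta_i$, then $|G|/e_i^2=\delta_i/w_i$. Writing $x_p$ for the $p$-part of a positive rational number $x$, we obtain
$$k(G)=\sum_i k_i,\qquad \delta(G)_p=\max_i\,(\delta_i/w_i)_p. \tag{1}$$
In particular,
$$\text{if } s=1,\text{ then } k(G)=k_1\text{ and }\delta(G)=\delta_1. \tag{2}$$
We use this notation whenever a normal subgroup $N$ has been chosen.

**Lemma 2.1.** *Let $(G,\alpha)$ be a pair.*

(a) *If $U\le G$, then $\delta(U)$ divides $|G:U|\,\delta(G)$.*

(b) *If $P\in\mathrm{Syl}_p(G)$, then $\delta(G)_p=\delta(P)$.*

(c) *If $C\trianglelefteq G$ and $G/C$ is cyclic, then $|G:C|$ divides $\delta(G)\delta(C)$.*

*Proof.* Restriction and induction give $d(U)\mid d(G)$ and $d(G)\mid |G:U|\,d(U)$. This proves (a) and (b).

For (c), we may assume by (b) that $G$ is a $p$-group. Apply Clifford theory to $C$. We have $|G:T_1|\le k(C)\le\delta(C)$. Since $T_1/C$ is cyclic, $|T_1:C|=k_1\le\delta(G)$. Thus $|G:C|\le\delta(G)\delta(C)$, and both sides are powers of $p$. ∎

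For $\delta(G)=1$, part (b) goes back to DeMeyer and Janusz [DJ].

Let $M(X)$ be the Schur multiplier of $X$. Throughout, $S$ denotes a nonabelian simple group. Call a prime *good for $S$* if it divides $|S|$ but not $|M(S)|$.

**Lemma 2.2.** *Let $(G,\alpha)$ be a pair and $N\trianglelefteq G$.*

(a) *If $N$ is a $\pi'$-group, there is a class $\beta$ on $G/N$ with $\delta(G/N,\beta)_p=\delta(G,\alpha)_p$ for all $p\in\pi$.*

(b) *If $N\cong S^n$ and $p$ is good for $S$, then $p^n$ divides $\delta(G,\alpha)$.*

*Proof.* In (b) put $\pi=\{p\}$. By Lemma 2.1(b), we may replace $\alpha$ by its $\pi$-part. It is then represented by a central extension of $G$ by a cyclic $\pi$-group $A$.

In both cases $H^2(N,A)=0=\mathrm{Hom}(N,A)$. So $A$ has a unique complement in the preimage of $N$, and this complement is normal in the whole extension. Hence $\alpha$ is inflated from a class $\beta$ on $G/N$.

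Now (a) follows from Lemma 2.1(b). Inflation of characters gives $d(G,\alpha)\mid d(G/N,\beta)$. Therefore $|N|$ divides $\delta(G,\alpha)$ for this modified $\alpha$, which proves (b). ∎

## 3. Simple groups

We use the known orders, multipliers, outer automorphism groups and minimal permutation degrees of the simple groups [At; KL, Chapter 5]. We also use two arithmetic theorems.

* **Zsigmondy.** For integers $x,e\ge2$, there is a prime modulo which $x$ has order $e$, unless $(x,e)=(2,6)$, or $e=2$ and $x+1$ is a power of $2$. Such a *primitive divisor* of $x^e-1$ is congruent to $1$ modulo $e$.
* **Størmer.** For each $b$, only finitely many integers $x\ge2$ have all prime divisors of $x^2-1$ at most $b$.

**Lemma 3.1.**

(a) *Every $S\not\cong A_6$ has at least two odd good primes. The only good prime for $A_6$ is $5$.*

(b) *If $S$ has at most two good primes, then some prime $r\ge5$ divides $|S|$ and satisfies $r^2\nmid|\mathrm{Aut}(S)|$.*

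(c) *The number of good primes tends to infinity with the degree of an alternating group, and with the rank of a group of Lie type.*

(d) *There is $b_0$ such that, if a prime $r>b_0$ divides $|M(S)|$, then $S$ has two good primes greater than $r$.*

(e) *For each $b$, only finitely many $S$ have at most one prime divisor greater than $b$.*

*Proof.* (a) and (b). First let $S$ be $\mathrm{PSL}_n(q)$ or $\mathrm{PSU}_n(q)$ with $n\ge5$. For $\mathrm{PSU}_6(2)$, the primes $5,7,11$ are good. Otherwise the following three primes are good: the characteristic, a primitive divisor of $q^4-1$, and a primitive divisor of $q^5-1$ or $q^{10}-1$, respectively.

Among the other simple groups, $|M(S)|$ has more than one prime divisor only in the following cases.

* $\Omega_7(3)$, ${}^2E_6(2)$, $M_{22}$, $Suz$ and $Fi_{22}$. Each has at least three good primes.
* $A_7$, $\mathrm{PSL}_3(4)$ and $\mathrm{PSU}_4(3)$, with good primes $5$ and $7$, and $A_6$, with good prime $5$. Here (b) holds with $r=5$.

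Every remaining group has at least three good primes, unless its order has only three prime divisors. By [He] and the classification, it is then one of
$$A_5,\ \mathrm{PSL}_2(7),\ \mathrm{PSL}_2(8),\ \mathrm{PSL}_2(17),\ \mathrm{PSL}_3(3),\ \mathrm{PSU}_3(3),\ \mathrm{PSU}_4(2).$$
These have $|M(S)|\le2$, and (b) holds for the largest prime divisor of $|S|$.

(c) and (d). For $A_n$, every prime between $5$ and $n$ is good. Let $S$ be classical over $\mathbb F_q$, of untwisted rank $m$. For $4\le i\le m/2$, a primitive divisor of $q^{2i}-1$ divides $|S|$ but not $6(q^2-1)$, so it is good. This gives at least $\lfloor m/2\rfloor-3$ good primes and proves (c).

There are at most $(m+1)/3+3$ primes up to $m+1$. So for large $m$, two good primes exceed $m+1$. If a prime $r\ge5$ divides $|M(S)|$, then $S$ is linear or unitary and $r\mid m+1$. This proves (d).

(e) We may assume $b\ge2$. By (c), the degree or rank of $S$ is bounded. Let $S$ be of Lie type over $\mathbb F_q$, where $q=\ell^a$ and $\ell$ is prime.

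If $a>\max(b,6)$, take primitive divisors of $\ell^a-1$ and $\ell^{2a}-1$, replacing the latter number by $\ell^{4a}-1$ for Suzuki groups. These are two prime divisors of $|S|$ greater than $b$. Hence $a$ is bounded.

If $\ell>b$, then all prime divisors of $q^2-1$ are at most $b$, since they divide $|S|$ and differ from $\ell$. Størmer's theorem now bounds $q$. ∎

As in [GN], we need the following classification.

**Theorem 3.2** (Guralnick [G, Theorem 1]). *If $S$ has a subgroup of prime power index $p^a>1$, then one of the following holds:*

* *$S=A_n$ and $p^a=n$;*
* *$S=\mathrm{PSL}_n(q)$ and $p^a=(q^n-1)/(q-1)$;*
* *$(S,p^a)$ is $(\mathrm{PSL}_2(11),11)$, $(M_{11},11)$, $(M_{23},23)$ or $(\mathrm{PSU}_4(2),27)$.*

## 4. Affine and linear groups with few orbits

An affine action of a group $X$ with linear part $V$ determines a class in $H^1(X,V)$. This class vanishes exactly when $X$ has a fixed point. The cohomological reduction in the next proof is standard; compare [AG].

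**Lemma 4.1.** *Let $H$ be a group of affine transformations of an affine space $\Omega$ over a finite $\mathbb F_p$-space $V$. Suppose that $V$ is an irreducible $H$-module, that $H$ contains no nontrivial translation, and that $H$ has no fixed point.*

*Then $H$ has a unique minimal normal subgroup $L=S_1\times\dots\times S_t$, where $S_i\cong S$ is nonabelian simple. Moreover $V=\bigoplus V_i$, where $V_i=[V,S_i]$ and $H^1(S_i,V_i)\ne0$. Finally, one of the following holds:*

(i) *$H$ has at least $t+1$ orbits on $\Omega$;*

(ii) *$p=2$, $S\cong\mathrm{PSL}_2(7)$, and $L$ is transitive with solvable point stabilizers.*

*Proof.* We begin with an observation. Let $X$ and $Y$ be subgroups, centralizing each other, of a group acting on a module $W$. If $W$ is semisimple for $Y$ and $C_W(Y)=0$, then
$$H^1(X,W)^Y=0. \tag{3}$$
Indeed, as a $Y$-module, $H^1(X,W)$ is a subquotient of the module of cochains, which is a direct sum of copies of $W$.

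*Step 1: the socle.* The group $H$ is nontrivial and faithful on $V$. Let $L$ be a minimal normal subgroup. Since $C_V(L)=0$, a fixed point of $L$ on $\Omega$ would be unique, hence fixed by $H$. So the affine action gives a nonzero $H$-invariant class in $H^1(L,V)$.

If $C_H(L)\ne1$, this contradicts (3) with $Y=C_H(L)$, by Clifford's theorem. Thus $C_H(L)=1$. Hence $L$ is nonabelian and is the only minimal normal subgroup of $H$.

*Step 2: the decomposition.* The irreducible $L$-summands $W$ of $V$ are $H$-conjugate, so they all have $H^1(L,W)\neq0$. If two factors $S_i,S_j$ acted nontrivially on $W$, inflation–restriction would embed $H^1(L,W)$ in $H^1(S_i,W)^{S_j}$, which is zero by (3). Hence $V=\bigoplus V_i$, and $S_j$ centralizes $V_i$ for $j\ne i$.

Put $\Lambda_i=\Omega/\bigoplus_{j\ne i}V_j$. Then $\Omega=\prod\Lambda_i$, and $H$ permutes the factors transitively. For $j\neq i$, the group $S_j$ acts on $\Lambda_i$ by translations, hence trivially. As $L$ has no fixed point, $S_i$ has none on $\Lambda_i$. So $H^1(S_i,V_i)\ne0$.

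Let $H_1$ be the group induced by $N_H(S_1)$ on $\Lambda_1$. It is irreducible on $V_1$. Its translations form an abelian normal subgroup, which must centralize the simple normal subgroup $S_1$ and is therefore trivial. So $H_1$ is faithful on $V_1$, and Step 1 gives $S\le H_1\le\mathrm{Aut}(S)$.

Suppose that $H_1$ is intransitive on $\Lambda_1$. Choose an orbit $\Delta_1$, and let $\Delta_i\subset\Lambda_i$ be its images under $H$. The number of indices $i$ with $x_i\in\Delta_i$ is an $H$-invariant function of $(x_i)\in\Omega$. It takes $t+1$ values, so (i) holds.

*Step 3: the case where $H_1$ is transitive.* Write $|V_1|=p^e$. The $S$-orbits on $\Lambda_1$ have a common length $p^a>1$, and $p^{e-a}$ divides $|H_1:S|$. Thus Theorem 3.2 applies.

We claim that $e=a$. Suppose not, so that $p$ divides $|\mathrm{Out}(S)|$. This excludes the four individual groups in Theorem 3.2.

Let $S=\mathrm{PSL}_n(\ell^h)$ with $\ell$ prime. A primitive divisor of $\ell^{nh}-1$ would equal $p$. It would not divide $2nh$, whereas $|\mathrm{Out}(S)|$ divides $2nh$. So we are in an exceptional case of Zsigmondy's theorem, and $S$ is $\mathrm{PSL}_2(8)$ or $\mathrm{PSL}_2(\ell)$ with $\ell=2^a-1$. For $\mathrm{PSL}_2(8)$ we get $p^e=27$, which is impossible since $7\nmid|\mathrm{GL}_3(3)|$.

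What remains is $p=2$, $a\ge3$ and $e=a+1$, with $H_1=\mathrm{Sym}(2^a)$ or $\mathrm{PGL}_2(2^a-1)$. Both groups contain an element of order $2^a$. But $\mathrm{GL}_{a+1}(2)$ does not, because $a+1\le2^{a-1}$. This proves the claim.

So $S$ is transitive on $\Lambda_1$. It also acts nontrivially on the $p^a-1$ nonzero vectors of $V_1$. In Theorem 3.2, $p^a$ is the minimal permutation degree of $S$, except when $(S,p^a)=(\mathrm{PSL}_2(7),8)$. We are therefore in this case. The group $L$ is transitive with point stabilizer $(C_7\rtimes C_3)^t$, and (ii) holds. ∎

Let $\mathcal C(c)$ be the class of groups whose nonabelian composition factors all have order at most $c$. It is closed under subgroups and quotients. The next lemma uses the usual structure theory of primitive linear groups.

**Lemma 4.2.** *Let $H\in\mathcal C(c)$ be an irreducible primitive linear group on a finite $\mathbb F_p$-space $W$, with at most $k$ orbits. Then either $|W|$ is bounded in terms of $c$ and $k$, or $H$ has a cyclic normal $p'$-subgroup of index at most $\log_2|W|$ that acts semiregularly on $W\setminus\{0\}$.*

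*Proof.* Normal subgroups of $H$ act homogeneously on $W$. Let $A$ be a maximal abelian normal subgroup. Then $A$ spans a field $\mathbb F_q$ in $\mathrm{End}(W)$, and $H_0=C_H(A)$ has index at most $\log_2q$. Let $n=\dim_{\mathbb F_q}W$. If $n=1$, then $H_0\le\mathbb F_q^\times$ and the second alternative holds. Assume $n\ge2$.

Every abelian normal subgroup of $H$ contained in $H_0$ lies in $A$. So the Fitting subgroup $F$ of $H_0$ has centre $A$. It has class at most $2$, since otherwise the penultimate nontrivial term of its lower central series would be abelian and noncentral. Coset representatives of $A$ in $F$ are then eigenvectors, with distinct characters, for the conjugation action of $F$ on $\mathrm{End}_{\mathbb F_q}(W)$. Thus $|F:A|\le n^2$.

Suppose that $H_0$ has $m$ components. By homogeneity, their product has a faithful absolutely irreducible module of dimension at most $n$. This module is a tensor product of nontrivial modules for the components, so $2^m\le n$. Hence the generalized Fitting subgroup $X=F^*(H_0)$ satisfies
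$$|X:A|\le B:=n^2c^{\log_2n}.$$

We have $C_{H_0}(X)=A$. At most $|\mathrm{Hom}(X/A,A)|\le B$ automorphisms of $X$ are trivial on both $A$ and $X/A$. Also $|\mathrm{Aut}(X/A)|\le B^{\log_2B}$. Therefore
$$q^n\le k|H|\le k\,q\,(\log_2q)\,B^{1+\log_2B}.$$
Since $\log_2q\le q^{2/3}$ and $n\ge2$, we get $q^{n/6}\le k\,2^{O_c((\log n)^2)}$. This bounds $n$, and then $q$. ∎

## 5. Minimal normal subgroups

Let $(G,\alpha)$ be a pair. If subgroups $X,Y$ centralize each other, then $(x,y)\mapsto[u_x,u_y]$ is a bicharacter on $X\times Y$. Consequently,
$$\text{if }[X,Y]=1\text{ and }X\text{ is perfect, then }\mathbb C^\alpha X\text{ and }\mathbb C^\alpha Y\text{ commute.}\tag{4}$$

**Lemma 5.1.** *Let $N\cong S^t$ be a minimal normal subgroup of $G$, and let $k=k(G,\alpha)$.*

(a) *The number of $G$-orbits on $\mathrm{Irr}(N,\alpha)$ is at least the number of $G$-classes of elements of $N$ of order prime to $|M(S)|$. In particular $t<k$, and $S$ has fewer than $k$ good primes.*

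(b) *$|N|$ is bounded in terms of $k$.*

*Proof.* (a) (Compare [F, Lemma 2.5].) The number of orbits is the dimension of the space of $G$-fixed elements of $\mathbb C^\alpha N$. Let $E$ be the derived subgroup of $\{\lambda u_x:\lambda\in\mathbb C^\times,\ x\in N\}$. It is a $G$-invariant perfect central extension of $N$, so the kernel of $E\to N$ is a quotient of $M(S)^t$.

Each $x\in N$ of order prime to $|M(S)|$ therefore has a unique lift to $E$ of the same order. The sums of these lifts over $G$-classes are linearly independent and $G$-fixed. For the last assertion, consider elements of good prime order with $1,\dots,t$ nontrivial coordinates.

(b) By (a) and Lemma 3.1(c), we may assume that $S$ is of Lie type of bounded rank over $\mathbb F_q$. We must bound $q$.

Identify $S$ with one factor of $N$. By (4) and the conjugacy of the factors, $k(N,\alpha)=k(S,\alpha)^t$. Also by (4), $NC_G(N)$ acts trivially on $\mathrm{Irr}(N,\alpha)$. Thus $k(S,\alpha)^t\le k\,t!\,|\mathrm{Out}(S)|^t$, and so $k(S,\alpha)=O_k(\log q)$.

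For large $q$, the universal cover $\hat S$ is the simply connected group of Lie type, and $k(S,\alpha)=|\mathrm{Irr}(\hat S\mid\lambda)|$ for some $\lambda\in\mathrm{Irr}(Z(\hat S))$. A maximally split torus contains $Z(\hat S)$ and has order at least $q-1$. Characters of this torus that are not conjugate under the Weyl group $W$ give disjoint principal series. Applying this to the extensions of $\lambda$ gives
$$k(S,\alpha)\ge\frac{q-1}{|Z(\hat S)|\,|W|}.$$
The denominator is bounded, so $q$ is bounded. ∎

Now let $N$ be an abelian minimal normal $p$-subgroup of $G$, and put $\Omega=\mathrm{Irr}(N,\alpha)$. The commutator form $[u_x,u_y]$ on $N$ is $G$-invariant, so it is nondegenerate or trivial.

In the first case $|\Omega|=1$. In the second, $\Omega$ consists of $|N|$ characters of degree one. It is then an affine space over the irreducible $G$-module $V=\mathrm{Hom}(N,\mathbb C^\times)$, and $G$ acts affinely. The group $H$ induced on $\Omega$ contains either all translations or no nontrivial translation.

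**Lemma 5.2.** *Suppose that $G$ is transitive on $\Omega$, with point stabilizer $T$.*

(a) *Every nonabelian composition factor of $G$ is a composition factor of $T/N$, except possibly $\mathrm{PSL}_2(7)$ when $p=2$.*

(b) *If $p$ is odd and $K\le M$ are normal subgroups of $G$ with $M/K\cong S^n$, then $M=(M\cap T)K$.*

*Proof.* We may assume $|\Omega|>1$. Then $T$ is the full preimage of a point stabilizer $H_x$. Either $H=V\rtimes H_x$, or Lemma 4.1(ii) holds and $H=LH_x$ with $L\cong\mathrm{PSL}_2(7)^t$. This proves (a).

In (b) we have $H=V\rtimes H_x$, and $V$ is its unique minimal normal subgroup. If $K$ acts nontrivially on $\Omega$, it is therefore transitive. Then $G=TK$ and the assertion follows. Otherwise the image of $M$ in $H$ is a quotient of $S^n$. It cannot have $V$ as a normal subgroup, so it is trivial and $M\le T$. ∎

**Lemma 5.3.** *Suppose that $G$ has $s\ge2$ orbits on $\Omega$.*

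(a) *For every $i$, we have $p\,(\delta_i)_p\le\delta(G)_p$ and $|\Omega_i|\ge|N|/\delta(G)_p$.*

(b) *The $p'$-part of $\delta(G)$ divides $\prod_i\delta_i$.*

(c) *If $G\in\mathcal C(c)$ and $G$ has no fixed point on $\Omega$, then $|N|\le s\,(c^s)!$.*

*Proof.* Here $w_i=|\Omega_i|/|N|$, so $(w_i)_p\le w_i<1$. Parts (a) and (b) follow from (1).

For (c), an intransitive $H$ contains no nontrivial translation, so Lemma 4.1(i) holds. Thus $t<s$ and $|N|\le s|H|\le s\,|\mathrm{Aut}(L)|\le s\,(c^s)!$. ∎

## 6. Composition factors and δ

**Proposition 6.1.** *For every $b$ there is $c$ such that, if $\delta(G,\alpha)$ has at most one prime divisor greater than $b$, then $G\in\mathcal C(c)$.*

*Proof.* We may assume $b\ge\max(b_0,2)$. Fix a set $\pi$ consisting of all primes greater than $b$, with at most one omitted. By Lemma 3.1(d), every $S$ whose order is divisible by a prime in $\pi$ has a good prime in $\pi$.

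We show by induction on $|G|$ that if $\delta(G,\alpha)$ is a $\pi'$-number, then all nonabelian composition factors of $G$ are $\pi'$-groups. Lemma 3.1(e) then finishes the proof.

Let $N$ be a minimal normal subgroup. If $N$ is a $\pi'$-group, apply Lemma 2.2(a) and induction. Otherwise, Lemma 2.2(b) shows that $N$ is abelian, so it is a $p$-group for an odd prime $p\in\pi$. By Lemma 5.3(a), $G$ is transitive on $\mathrm{Irr}(N,\alpha)$. Now (2), Lemma 5.2(a) and induction applied to $T_1/N$ give the claim. ∎

**Proposition 6.2.** *Let $(G,\alpha)$ be a pair. Let $K\le M$ be normal subgroups of $G$, with $K$ solvable and $M/K\cong S^n$. Let $p$ be an odd good prime for $S$. If $G\in\mathcal C(c)$ and $\delta(G)_p\le D$, then*
$$n\le C\log_p\delta(G)_p,$$
*where $C$ depends only on the positive integers $c$ and $D$. In particular, if $n\ge1$, then $p$ divides $\delta(G)$.*

*Proof.* Put $B=D\,(c^D)!$ and $C=B!$. We use induction on $|K|$. If $K=1$, apply Lemma 2.2(b). Otherwise choose a minimal normal subgroup $N\le K$ of $G$. If $N$ is a $p'$-group, apply Lemma 2.2(a) and induction. So let $N$ be a $p$-group, and put $T=T_1$.

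Suppose that $G$ is transitive on $\mathrm{Irr}(N,\alpha)$. By Lemma 5.2(b), $(M\cap T)/(K\cap T)\cong S^n$. By (2), induction applied to $T/N$ gives the result.

Suppose that $G$ is intransitive. By Lemma 5.3(a), there are at most $D$ orbits, and $|N|\le D$ if there is a fixed point. Together with Lemma 5.3(c), this gives $|G:T|\le|N|\le B$.

Hence $(M\cap T)K/K$ has index at most $B$ in $M/K$. Its core $M_0/K$ in $M/K$ is $T$-invariant and has index at most $B!$. So $M_0/K\cong S^{n-m}$ with $m\le C$. Moreover $(M_0\cap T)/(K\cap T)\cong M_0/K$. Induction applied to $T/N$, and Lemma 5.3(a), give
$$n-m\le C\log_p(\delta_1)_p\le C\bigl(\log_p\delta(G)_p-1\bigr).$$
The result follows. ∎

## 7. Proofs of Theorems C and B

**Proof of Theorem C.** We bound $\delta(G,\alpha)$ by induction on $k=k(G,\alpha)$. If $k=1$, then $\delta=1$. Let $k\ge2$, and let $F$ bound $\delta$ for all pairs with fewer than $k$ characters.

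Applying (2) repeatedly, we may assume that $G$ has a minimal normal subgroup $N$ such that $G$ is intransitive on $\Omega=\mathrm{Irr}(N,\alpha)$. Then $k_i<k$, so $\delta_i\le F$ for all $i$. By (1), $\delta(G)$ divides $|N|\prod\delta_i$. It therefore suffices to bound $|N|$ in terms of $k$.

By Lemma 5.1(b), we may assume that $N$ is an abelian $p$-group. By Lemma 5.3(b), every prime divisor of $\delta(G)$ other than $p$ is at most $F$. Proposition 6.1 gives $G\in\mathcal C(c)$, with $c$ depending only on $k$. By Lemma 5.3(c), we may now assume that $G$ has a fixed point on $\Omega$. We use it to identify $\Omega$ with the irreducible module $V$.

Each $v\in\Omega$ is a character of degree one. So the restriction of $\alpha$ to the stabilizer $G_v$ is inflated from the Clifford class on $G_v/N$. By Lemma 2.1(b), the two classes give the same $p'$-part of $\delta$. Thus
$$\delta(G_v,\alpha)_{p'}\le F\quad\text{for all }v\in V,\text{ including }v=0. \tag{5}$$

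Choose a decomposition $V=W_1\oplus\dots\oplus W_t$ into nonzero subspaces permuted by $G$, with $t$ maximal. The number of nonzero coordinates of a vector is $G$-invariant, so $t<k$. The stabilizer $J$ of $W=W_1$ has index $t$. It acts irreducibly and primitively on $W$. It has at most $k$ orbits there, because nonzero vectors of $W$ that are $G$-conjugate are $J$-conjugate. It remains to bound $|W|$.

Put $C=C_J(W)$ and $a=\log_2|W|$. By Lemma 4.2, we may assume that $J/C$ has a cyclic normal $p'$-subgroup $U/C$, of index at most $a$, acting semiregularly on $W\setminus\{0\}$.

Take $0\ne v\in W$. Then $G_v\le J$ and $G_v\cap U=C$. So $|G_v:C|\le a$, and also $|G:U|\le ka$. By Lemma 2.1(a), (c) and (5),
$$|U:C|\le\delta(U)_{p'}\,\delta(C)_{p'}\le(kaF)(aF).$$
Consequently
$$|W|\le k\,|J:C|\le k^2F^2(\log_2|W|)^3.$$
This bounds $|W|$, and hence $|N|=|W|^t$.

The last assertion of the theorem follows because $\delta$ is the sum of the squares of the integers $\chi(1)/(d\,\theta(1))$. ∎

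**Proof of Theorem B.** By Theorem C, $\delta(G)\le f(k)$. Proposition 6.1 gives $G\in\mathcal C(c)$, with $c$ depending only on $k$.

Put $K=\mathrm{Sol}(G)$. Every $S$ has an odd good prime, by Lemma 3.1(a). So Proposition 6.2 bounds the multiplicity of each $S$ in the socle of $G/K$. This socle therefore has order bounded in terms of $k$. Since $G/K$ embeds in the automorphism group of its socle, the theorem follows. ∎

## 8. Proof of Theorem A

We use Higgs's theorem [Hi, Theorem A] that if $k(G,\alpha)=2$, then the two degrees are equal. Thus $k\le2$ implies $\delta\le2$. Lemma 5.3(b) now gives the following.

> **(∗)** Suppose that $k(G,\alpha)\le3$, that $N$ is an abelian minimal normal $p$-subgroup, and that $G$ is intransitive on $\mathrm{Irr}(N,\alpha)$. Then no odd prime other than $p$ divides $\delta(G,\alpha)$.

By (∗) and repeated use of (2), if $G$ is solvable and $k\le3$, then $\delta$ has at most one odd prime divisor.

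Let $(G,\alpha)$ be a counterexample to Theorem A with $|G|$ minimal. By (1),
$$T_i/N\text{ is solvable for every }1\ne N\trianglelefteq G\text{ and every }i. \tag{6}$$
Let $N$ be a minimal normal subgroup of $G$.

**Case 1: $N\cong S^t$ is nonabelian.** This case also follows from [F, Lemma 2.5]. We give a direct proof, starting with the same reduction.

By (4), $N$ fixes every $\alpha$-character of $C_G(N)$. Since $N\cap C_G(N)=1$, (6) forces $C_G(N)=1$. By Lemma 5.1(a), $t\le2$ and $S$ has at most two good primes.

Suppose $t=1$. By Lemma 3.1(b), some prime $r\ge5$ divides $|G|$ exactly once. Then $\alpha$ has $r'$-order. So $\mathrm{Irr}(G,\alpha)$ can be identified with $\mathrm{Irr}(\tilde G\mid\lambda)$, where $\tilde G$ is a central extension of $G$ by an $r'$-group and $\lambda$ is a linear character of that group.

The squares of the degrees sum to $|G|$, so one of these characters has degree prime to $r$. Its $r$-block has defect one, and all characters of the block lie over $\lambda$. By Brauer's theory of blocks of defect one [N, Chapter 11], the block has $e+(r-1)/e$ characters for some $e\mid r-1$. This number is at least $2\sqrt{r-1}\ge4$, a contradiction.

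Suppose $t=2$. Two good primes would give at least five classes in Lemma 5.1(a). Hence $S=A_6$. There are exactly three $G$-orbits on $\mathrm{Irr}(N,\alpha)$, and each $k_i=1$. By [At], the list of degrees in $\mathrm{Irr}(A_6,\alpha)$ is one of
$$(1,5,5,8,8,9,10),\quad(4,4,8,8,10,10),\quad(3,3,6,9,15),\quad(6,6,12,12).$$
The two factors of $N$ have the same list, and the degrees for $N$ are the pairwise products. At most three distinct products can occur, so the list is the last one. The three orbits then have lengths $4,8,4$.

Since $k_i=1$, every $|T_i/N|$ is a square. Thus both $|G/N|/4$ and $|G/N|/8$ are squares, which is impossible.

**Case 2: $N$ is an abelian $p$-group.** We first note that $\delta(G)$ has at most one odd prime divisor. If $G$ is intransitive on $\Omega=\mathrm{Irr}(N,\alpha)$, this is (∗). If $G$ is transitive, it follows from (2), (6) and the solvable case above.

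By Proposition 6.2 and Lemma 3.1(a), every simple factor of the socle of $G/\mathrm{Sol}(G)$ is therefore $A_6$, and $5$ divides $\delta(G)$.

If $G$ were transitive on $\Omega$, then $A_6$ would be a composition factor of $T_1/N$ by Lemma 5.2(a), contrary to (6). So $G$ is intransitive, and (∗) gives $p=5$.

By (6), all point stabilizers are solvable. Hence $G$ has no fixed point on $\Omega$, and the kernel of the action is solvable. Lemma 4.1 applies to the induced group $H$. In particular $\mathrm{Sol}(H)=1$, so $H=G/\mathrm{Sol}(G)$. Its socle is $A_6^t$, with $t\le2$. In the notation of that lemma,
$$|V_1|^t=|\Omega|\le3|H|\le3\cdot t!\cdot1440^t.$$
So $|V_1|\le4320<5^6$, and $\dim V_1\le5$.

In characteristic $5$, the nontrivial absolutely irreducible modules of $A_6$ have dimensions $5,5,8,10$. Those of dimension $5$ have defect zero. Hence $V_1$ is a projective $A_6$-module, and $H^1(A_6,V_1)=0$. This contradicts Lemma 4.1. ∎

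## 9. Proof of Theorem D

Let $A$ be a cyclic group of order $n=|H|$. Let $\Gamma=A\wr H$ be the regular wreath product, with base group $B=A^H$. The diagonal subgroup $Z\cong A$ of $B$ is central in $\Gamma$, and $H$ is a quotient of $\Gamma/Z$. Let $\theta$ be a faithful linear character of $Z$.

A character $\mu=(\mu_h)_{h\in H}$ of $B$ lies over $\theta$ exactly when $\prod_h\mu_h=\theta$. Suppose that the stabilizer of such a $\mu$ in $H$ has order $m$. Then $h\mapsto\mu_h$ is constant on the cosets of this stabilizer, so $\theta$ is an $m$-th power in $\mathrm{Irr}(A)$. But $\theta$ generates this cyclic group of order $n$, and $m\mid n$. Hence $m=1$.

Thus every $\mu$ over $\theta$ induces irreducibly to $\Gamma$, and every character in $\mathrm{Irr}(\Gamma\mid\theta)$ has degree $|H|$. Taking $H=A_5$ disproves the equal-degree conjecture. ∎

## References

[AG] M. Aschbacher and R. Guralnick, Some applications of the first cohomology group, *J. Algebra* 90 (1984), 446–460.

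[At] J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker and R. A. Wilson, *Atlas of Finite Groups*, Clarendon Press, 1985.

[DJ] F. R. DeMeyer and G. J. Janusz, Finite groups with an irreducible representation of large degree, *Math. Z.* 108 (1969), 145–153.

[F] X. Fan, Navarro's Problem 2.5, the Héthelyi–Külshammer conjecture, and Brauer's Problem 21, arXiv:2612.02126.

[G] R. M. Guralnick, Subgroups of prime power index in a simple group, *J. Algebra* 81 (1983), 304–311.

[GN] R. Guralnick and G. Navarro, Modular characters, Hall subgroups, and normal complements, arXiv:2406.16184.

[He] M. Herzog, On finite simple groups of order divisible by three primes only, *J. Algebra* 10 (1968), 383–388.

[Hi] R. J. Higgs, Groups with two projective characters, *Math. Proc. Cambridge Philos. Soc.* 103 (1988), 5–14.

[HI] R. B. Howlett and I. M. Isaacs, On groups of central type, *Math. Z.* 179 (1982), 555–569.

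[I] I. M. Isaacs, *Character Theory of Finite Groups*, AMS Chelsea, 2006.

[JZ] A. Jaikin-Zapirain, On the number of conjugacy classes of finite nilpotent groups, *Adv. Math.* 227 (2011), 1129–1143.

[KL] P. Kleidman and M. Liebeck, *The Subgroup Structure of the Finite Classical Groups*, Cambridge University Press, 1990.

[MRS] J. M. Martínez, N. Rizo and L. Sanus, The blocks with five irreducible characters, arXiv:2306.04267.

[N] G. Navarro, *Characters and Blocks of Finite Groups*, Cambridge University Press, 1998.

[NR] G. Navarro and N. Rizo, Certain irreducible characters over a normal subgroup, *J. Group Theory* 20 (2017); arXiv:1609.00262.
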